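\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\Div}{\operatorname{div}}

\begin{document}

\title{Ends of properly embedded minimal hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the ends of a connected, properly embedded minimal hypersurface in $\RR^4$, $\RR^5$ or $\RR^6$ are linearly ordered by height, and that every middle end is isolated and has Euclidean volume growth. Hence there are at most two limit ends, and only countably many ends. Nothing is assumed about curvature, volume growth or topology. This extends theorems of Frohman--Meeks and Collin--Kusner--Meeks--Rosenberg for surfaces.

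As an application, we extend Collin's theorem to $\RR^4$ under the condition $|A|^2\le \Lambda\log(2+|p|)$: finite topology and more than one end imply finite total curvature. In particular, the catenoid is the only complete embedded minimal hypersurface in $\RR^4$ with bounded curvature, finite topology and two ends.
\end{abstract}

\maketitle

\section{Introduction}

The global theory of properly embedded minimal surfaces in $\RR^3$ with more than one end rests on three theorems. Frohman--Meeks \cite{FM} proved that the ends are linearly ordered by their height over a plane. Collin--Kusner--Meeks--Rosenberg \cite{CKMR} proved that only the top and bottom ends can be limit ends. Collin \cite{Collin} proved that finite topology implies finite total curvature, so that by Schoen's moving plane argument \cite{Schoen} the catenoid is the only example with finite topology and two ends.

In higher dimensions, the ends are well understood if the total curvature is finite \cite{Anderson,Schoen}, and, up to $\RR^6$, if the Morse index is finite \cite{Tysk,CL,CLMS,Mazet}. Properness alone gives no such control: even for surfaces it allows very fast area growth \cite{CMM}. The recent structure theorems of Colding--Minicozzi \cite{CM} and Aryan--McWeeney \cite{AM} assume that the hypersurface is confined, for instance to a slab or a halfspace. To our knowledge, it was not known whether the space of ends of a properly embedded minimal hypersurface is subject to any restriction.

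In the present paper, we extend the first two theorems to $\RR^4$, $\RR^5$ and $\RR^6$ with no additional hypothesis, and the third to $\RR^4$ with a hypothesis on the growth of the curvature.

\subsection{Ordering of ends and limit ends}
We write points of $\RR^{n+1}$ as $p=(x,y)\in\RR^n\times\RR$, where $n\geq 3$. Recall that a \emph{limit end} is a non-isolated point of the space of ends. We compare heights by means of the following objects.

\begin{definition}[walls]\label{def_wall}
A \emph{horizontal planar end} is the graph over $\{|x|>R\}$ of a solution $u$ of the minimal surface equation with $u=a+O(|x|^{2-n})$ for some $a\in\RR$. A \emph{planar end} is a rotated copy of such a graph. It is a \emph{wall} for $M$ if it is disjoint from $M$ or contained in $M$.
\end{definition}

A wall $P$ divides the complement of a large ball into an upper and a lower side. Each end $e$ of $M$ lies above $P$, lies below $P$, or is represented by $P$. We put $\sigma_P(e)=1$, $-1$ or $0$ accordingly.

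\begin{theorem}[Ordering of ends]\label{thm_order}
Let $M\subset\RR^{n+1}$, $3\le n\le 5$, be a connected, properly embedded minimal hypersurface with more than one end. After a rotation, the relation
\[
e<e'\quad\Longleftrightarrow\quad \sigma_P(e)<\sigma_P(e')\ \text{ for some horizontal wall } P
\]
is a linear order on the ends of $M$.
\end{theorem}

An end that is neither the largest nor the smallest is called a \emph{middle end}.

\begin{theorem}[Structure of middle ends]\label{thm_middle}
In the setting of Theorem \ref{thm_order}:
\begin{enumerate}
\item Every middle end is isolated. It has a representative that lies in a horizontal slab, has Euclidean volume growth, and has the horizontal hyperplane with finite multiplicity as its tangent cone at infinity.
\item Only finitely many ends lie between any two middle ends.
\end{enumerate}
\end{theorem}

Thus the middle ends are ordered like an interval of $\ZZ$, and we obtain:

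\begin{corollary}[Topological obstruction]\label{cor_limit}
A connected, properly embedded minimal hypersurface in $\RR^4$, $\RR^5$ or $\RR^6$ has at most two limit ends and at most countably many ends. For example, for $3\le n\le5$ the complement of a Cantor set in a closed connected $n$-manifold has no proper minimal embedding in $\RR^{n+1}$.
\end{corollary}

The number two is attained by the periodic examples of Kaabachi--Pacard \cite{KP}.

\subsection{Finite total curvature and uniqueness of the catenoid}
In $\RR^4$ we can say more, and also describe the top and bottom ends.

\begin{theorem}[Finite total curvature]\label{thm_collin}
Let $M\subset\RR^4$ be a connected, properly embedded minimal hypersurface with more than one end. Suppose that $H_2(M;\ZZ_2)$ is finite and that
\begin{equation}\label{eq_curv}
|A|^2(p)\le \Lambda\log(2+|p|)\qquad\text{for some }\Lambda<\infty .
\end{equation}
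Then $M$ has finitely many ends, and all of them are planar. In particular, $\int_M|A|^3<\infty$.
\end{theorem}

The closest earlier result is due to Aryan--McWeeney \cite{AM}. They proved topological halfspace theorems for hypersurfaces of bounded curvature in $\RR^4$, including a criterion for finite total curvature in a slab. In Theorem \ref{thm_collin}, confinement and cubic volume growth are conclusions, and the curvature may be unbounded.

Aryan--McWeeney--Tinaglia \cite{AMT} showed that a complete, connected, embedded minimal hypersurface in $\RR^4$ with bounded curvature and finite second Betti number is proper. Schoen \cite{Schoen} showed that a complete connected minimal hypersurface with exactly two ends, both planar, is a catenoid. Combining these results with Theorem \ref{thm_collin} gives:

\begin{corollary}[Uniqueness of the catenoid]\label{cor_catenoid}
Let $M\subset \RR^4$ be a complete, connected, embedded minimal hypersurface with finite topology and exactly two ends. If $M$ has bounded curvature, or if $M$ is proper and satisfies \eqref{eq_curv}, then $M$ is a catenoid.
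\end{corollary}

Here, finite topology means that $M$ is the interior of a compact manifold with boundary.

Two questions are left open. First, Collin's theorem in $\RR^3$ needs no curvature hypothesis, and we do not know whether \eqref{eq_curv} can be dropped. Second, we do not treat $n\geq6$. For $n=6$ the only missing step is Theorem \ref{thm_stable} below. The stable Bernstein theorem in $\RR^7$ is now known \cite{HLW}, but we need a statement for hypersurfaces with boundary.

\subsection{Walls and lower envelopes}
The proofs of Theorems \ref{thm_order} and \ref{thm_middle} follow the plan of \cite{CHM,FM,CKMR}. Minimizing area in the complement of $M$ produces a stable hypersurface with compact boundary that separates two given ends. It does not come with an area bound, since it only minimizes in a region bounded by $M$. We get the bound from the $\mu$-bubble estimates of \cite{CLan,CLMS,Mazet}, and the ends of the stable hypersurface then serve as walls. A middle end is trapped between two walls, where an explicit subharmonic function controls its volume.

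The top and bottom ends are only known to lie in halfspaces, and could a priori have infinitely many sheets. Aryan--McWeeney \cite{AM} study hypersurfaces in a halfspace through compact components of level sets of the height. We also look for closed surfaces in $M$, but find them differently.

\smallskip
\noindent\textbf{The envelope argument.} We touch the end from below by cones of slope one. The heights of the vertices define a bounded Lipschitz supersolution $U$ of the minimal surface equation on an exterior domain of $\RR^3$. An energy estimate yields large spheres near which $U$ is almost constant. Over these spheres the vertex itself must be the touching point, so the graph of $U$ is a smooth $2$-sphere in $M$. Finiteness of $H_2(M;\ZZ_2)$ then forces these spheres to bound an exhaustion of the end, which therefore has density one.

\smallskip
Section \ref{sec_prelim} fixes notation. Section \ref{sec_stable} treats stable hypersurfaces with compact boundary, and Section \ref{sec_walls} constructs walls. Theorems \ref{thm_order} and \ref{thm_middle} are proved in Section \ref{sec_order}, and Theorem \ref{thm_collin} in Section \ref{sec_collin}.

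\section{Preliminaries and notation}\label{sec_prelim}

Hypersurfaces are smooth, and have no boundary unless stated otherwise. We denote by $B_r$ the open ball of radius $r$ about the origin in $\RR^{n+1}$, by $|E|$ the volume of $E$, and by $\eta$ the outward conormal. A \emph{representative} of an end of $M$ is the closure of the corresponding component of $M\setminus \overline B_r$, where $\partial B_r$ is transverse to $M$.

Let $E$ be a properly embedded minimal hypersurface with compact boundary. If $E$ is compact, then $n|E|=\int_{\partial E}p\cdot\eta$. In general, let $\Gamma$ be the part of $\partial E$ in $B_{s_0}$, and suppose that the rest of $\partial E$ lies outside $B_{s_1}$. The monotonicity formula says that
\begin{equation}\label{eq_mono}
s\mapsto s^{-n}\Big(|E\cap B_s|-\frac1n\int_\Gamma p\cdot \eta\Big)\quad\text{is nondecreasing on }(s_0,s_1).
\end{equation}
If $E$ is noncompact, then it has infinite volume. If moreover $|E\cap B_r|\le Cr^n$ for all $r$, we say that $E$ has \emph{Euclidean volume growth}. In that case, the rescalings $\lambda^{-1}E$ subconverge as $\lambda\to\infty$ to stationary integral cones, the \emph{tangent cones at infinity}. Their density is the limit of $|E\cap B_r|/(\omega_nr^n)$, and it is at least one. See \cite{SimonGMT} for these facts.

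The Michael--Simon inequality \cite{MS} gives
\begin{equation}\label{eq_sob}
\|f\|_{L^{2n/(n-2)}(E)}\le C\|\nabla f\|_{L^2(E)}
\end{equation}
for Lipschitz functions $f$ with compact support in $E\setminus\partial E$.

We also use the following consequence of \cite{Allard,AA,SimonEnds} and \cite[Proposition 3]{Schoen}.

\begin{theorem}[regularity at infinity]\label{thm_reg}
If some tangent cone at infinity of $E$ is a hyperplane of multiplicity one, then $E$ coincides with a planar end outside a compact set.
\end{theorem}

The graph function of a horizontal planar end satisfies $|D^ku|=O(|x|^{2-n-k})$ for $k\geq1$, and planar ends are regular at infinity in the sense of \cite{Schoen}. Two disjoint planar ends are parallel.

\section{Stable hypersurfaces with compact boundary}\label{sec_stable}

In this section we prove a version with boundary of the theorem of \cite{CL,CLMS,Mazet} that finite index implies finite total curvature. The argument uses their methods, and we include it because their statements concern hypersurfaces without boundary.

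\begin{theorem}[stable ends]\label{thm_stable}
Let $3\le n\le5$. Let $\Sigma\subset\RR^{n+1}\setminus B_R$ be a connected, noncompact, properly embedded, two-sided stable minimal hypersurface with nonempty compact boundary in $\partial B_R$. Then, outside a compact set, $\Sigma$ is a finite disjoint union of planar ends.
\end{theorem}

The main input is the following estimate. For a compact domain $\Omega\subset\Sigma$ that contains a neighborhood of $\partial \Sigma$, we write $\partial'\Omega=\partial\Omega\setminus\partial\Sigma$.

\begin{theorem}[$\mu$-bubble estimate \cite{CLan,CLMS,Mazet}]\label{thm_bubble}
For $3\le n\le 5$ there are constants $L,V<\infty$ with the following property. Let $\Sigma$ be as above, with the metric $\tilde g=|p|^{-2}g$. Every smooth compact domain $\Omega$ that contains a neighborhood of $\partial\Sigma$ lies in a smooth compact domain $\Omega_*$, contained in the $L$-neighborhood of $\Omega$, such that each component of $\partial'\Omega_*$ has $\tilde g$-volume at most $V$.
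\end{theorem}

For $n=3$ this is proved in \cite{CLan}. For $n=4$ it is \cite[Theorems 3.1 and 4.1]{CLMS}, and for $n=5$ it is \cite[Theorems 3.1 and 4.1]{Mazet}, in both cases followed by the volume bound \cite[Theorem 1]{AX} on each component. The boundary of $\Sigma$ plays no role in these results. Indeed, the spectral curvature bound for $\tilde g$ comes from the stability inequality by a pointwise computation, and $\Omega_*$ is found by minimizing among domains that lie between $\Omega$ and its $L$-neighborhood.

\begin{proof}[Proof of Theorem \ref{thm_stable}]
We first count boundary components, following Li--Wang \cite{LW}.

\begin{claim}[number of boundary components]\label{claim_count}
There is $k<\infty$ with the following property. If $\Omega$ is a connected smooth compact domain that contains a neighborhood of $\partial\Sigma$, and if no component of $\Sigma\setminus\Omega$ is bounded, then $\partial'\Omega$ has at most $k$ components.
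\end{claim}

\begin{proof}[Proof of Claim \ref{claim_count}]
Let $\mathcal H$ be the space of closed and coclosed $L^2$ one-forms on $\Sigma$ that, near $\partial\Sigma$, are differentials of harmonic functions vanishing on $\partial\Sigma$. We show that $k=\dim\mathcal H$ is finite and has the stated property.

Let $\alpha\in\mathcal H$ and $h=|\alpha|$. Since $\operatorname{Ric}\geq-\frac{n-1}n|A|^2$, the Bochner formula gives $h\Delta h\geq-\frac{n-1}{n}|A|^2h^2$. By stability, for $\varphi\in C^\infty_c(\Sigma\setminus\partial\Sigma)$ we get
\[
\int|\nabla(\varphi h)|^2\le\int h^2|\nabla \varphi|^2+\frac{n-1}n\int|A|^2\varphi^2h^2\le \int h^2|\nabla \varphi|^2+\frac{n-1}n\int|\nabla(\varphi h)|^2 .
\]
Fix a compact neighborhood $K$ of $\partial\Sigma$. Since $h\in L^2$, we can let $\varphi$ tend to a function that vanishes near $\partial\Sigma$ and equals one outside $K$. Then \eqref{eq_sob} yields
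\[
\|\alpha\|_{L^2(K')}\le C(K')\|\alpha\|_{L^2(K)}\qquad\text{for every compact }K'\supset K.
\]
In particular, $\|\cdot\|_{L^2(K)}$ is a norm on $\mathcal H$. By interior and boundary elliptic estimates, $\|\alpha\|_{W^{1,2}(K)}\le C\|\alpha\|_{L^2(K)}$. Hence $\dim\mathcal H<\infty$ by Rellich's theorem.

Now let $S_1,\dots,S_m$ be the components of $\partial'\Omega$, and choose disjoint thin collars $S_i\times[0,1]$ on the outside of $\Omega$. Let $\beta_i$ be a closed one-form that is supported in the $i$-th collar and has integral one across it. Let $\mathcal D$ be the $L^2$-closure of $\{df:f\in C_c^\infty(\Sigma\setminus\partial\Sigma)\}$. The projection of $\beta_i$ to $\mathcal D^\perp$ belongs to $\mathcal H$.

Suppose that $\sum c_i\beta_i\in\mathcal D$. By \eqref{eq_sob}, this form equals $df$ for some $f\in L^{2n/(n-2)}$ that vanishes on $\partial\Sigma$. The function $f$ is locally constant off the collars. It vanishes on $\Omega$, which is connected, and on the remaining components, which have infinite volume. Thus all $c_i$ are zero. So the $m$ projections are linearly independent, and $m\le k$.
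\end{proof}

Given $s>R$, choose a regular value $t>s$ of $|p|$ so large that $\Sigma\cap \overline B_s$ lies in a single component of $\Sigma\cap \overline B_t$. Apply Theorem \ref{thm_bubble} to $\Omega=\Sigma\cap\overline B_t$. Since $\log|p|$ is $1$-Lipschitz for $\tilde g$, we have $\Omega_*\subset \overline B_{e^Lt}$.

Take the component of $\Omega_*$ that contains $\Sigma\cap \overline B_s$, add the bounded components of its complement, and call the result $\Omega_1$. Then $\partial'\Omega_1$ lies outside $B_t$. By Claim \ref{claim_count}, it consists of at most $k$ components of $\partial'\Omega_*$. Hence
\[
n|\Omega_1|=\int_{\partial\Omega_1}p\cdot\eta\le C+kV(e^Lt)^n .
\]
Applying \eqref{eq_mono} to $\Omega_1$ between the radii $s$ and $t$, we get $|\Sigma\cap B_s|\le Cs^n$ with $C$ independent of $s$.

By the curvature estimates of \cite{SSY} and Simons' theorem on stable cones \cite{Simons}, the rescalings $\lambda^{-1}\Sigma$ now subconverge smoothly away from the origin to hyperplanes of finite multiplicity. As $S^{n-1}$ is simply connected, $\Sigma$ has finitely many ends, and each of them converges with multiplicity one. Theorem \ref{thm_reg} completes the proof.
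\end{proof}

\section{Construction of walls}\label{sec_walls}

From now on, $M$ is as in Theorem \ref{thm_order}. For a wall that is not horizontal, we define $\sigma_P$ by calling either side the upper one.

\begin{proposition}[existence of walls]\label{prop_wall}
For any two ends $e\neq e'$ of $M$ there is a wall $P$ with $\sigma_P(e)\ne\sigma_P(e')$. If a wall $P_0$ is given, then $P$ can be chosen parallel to $P_0$.
\end{proposition}

\begin{proof}
Let $S=M\cup P_0$, or $S=M$ if no wall is given. Put $N=\RR^{n+1}\setminus\overline B_R$. We take $R$ so large that $S\cap N$ is properly embedded in $N$ without boundary, and that $e$ and $e'$ belong to different components $E$ and $E'$ of $S\cap N$. Since $N$ is simply connected, every connected, properly embedded hypersurface in $N$ has exactly two sides.

Let $O$ be the side of $E$ that does not contain $E'$, and let $O'$ be the side of $E'$ that does not contain $E$. Let $W$ be the component of $N\setminus S$ adjacent to $E$ on the side opposite to $O$. The open sets $O$, $W$ and $O'$ are pairwise disjoint.

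\begin{claim}[stable barrier]\label{claim_barrier}
There is an open set $F$ with $O\subset F\subset O\cup E\cup W$ whose boundary $\Sigma$ in $N$ is a properly embedded, stable minimal hypersurface. Each component of $\Sigma$ lies in $W$ or is a component of $S\cap N$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim_barrier}]
For $\rho>R$, let $F_\rho$ minimize perimeter in $N\cap B_{\rho+1}$ among all sets that, up to null sets, lie between $O$ and $O\cup W$ and agree with $O$ outside $B_\rho$.

We check that the constraint is locally inactive. A point of $E\cap B_\rho$ has a neighborhood $Z$, independent of $\rho$ for large $\rho$, in which $E$ is a graph separating $O$ from $W$ and in which $O$ minimizes perimeter. If $G$ differs from $F_\rho$ only in a compact subset of $Z$, then $G\cup O$ is admissible. Thus, in $Z$,
\[
\Per(F_\rho)\le\Per(G\cup O)\le \Per(G)+\Per(O)-\Per(G\cap O)\le \Per(G).
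\]
At the other points of $\partial W\cap N$, the hypersurface $S$ locally separates $W$ from the complement of $O\cup W$, and the same argument applies to the complement of $F_\rho$. Near all remaining points there is nothing to check.

Therefore $F_\rho$ locally minimizes perimeter in $N\cap B_\rho$, and its boundary is smooth there because $n\le 6$. By the strong maximum principle, each component of this boundary lies in $W$ or in $S$. Normal variations into $W$ are admissible in both cases. So the second variation is nonnegative on nonnegative functions, which implies stability.

By compactness and regularity for minimizers \cite{SimonGMT}, a subsequence of the $F_\rho$ converges to a set $F$. The boundaries converge smoothly with multiplicity one, so $\Sigma$ is stable. The last assertion follows again from the strong maximum principle.
\end{proof}

A generic path from $O$ to $O'$ in $N$ crosses $\Sigma$ an odd number of times. Hence some component $\Sigma_0$ of $\Sigma$ has $O$ and $O'$ on different sides. Both $O$ and $O'$ are unbounded, and both reach $\partial B_R$. So $\Sigma_0$ is unbounded and reaches $\partial B_R$, since otherwise a large sphere, or a sphere slightly larger than $\partial B_R$, would connect $O$ to $O'$ in $N\setminus\Sigma_0$.

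Choose $R'>R$ with $\partial B_{R'}$ transverse to $\Sigma_0$. Then $\Sigma_0\setminus B_{R'}$ has finitely many components, each with nonempty compact boundary. By Theorem \ref{thm_stable}, outside a large ball $\Sigma_0$ is a union of disjoint planar ends $P_1,\dots,P_m$. These are walls by Claim \ref{claim_barrier}. They are parallel to each other, and to $P_0$ if it is given.

Suppose that $\sigma_{P_i}(e)=\sigma_{P_i}(e')$ for all $i$. None of these values is zero, as $P_i$ represents at most one end. Since the $P_i$ are disjoint parallel graphs, $e$ and $e'$ then have representatives that miss $\Sigma_0$ and lie on the same side of it. This is impossible, because $E\subset\overline O$ and $E'\subset \overline{O'}$.
\end{proof}

\section{Ordering of ends and middle ends}\label{sec_order}

In this section we prove Theorems \ref{thm_order} and \ref{thm_middle}. By Proposition \ref{prop_wall} there is a wall, and we rotate so that it is horizontal. By the same proposition, any two ends are then distinguished by a horizontal wall. Both proofs use the following lemma, which we establish at the end of the section.

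\begin{lemma}[volume growth in a slab]\label{lem_slab}
Let $E\subset\RR^{n+1}$ be a noncompact, properly embedded minimal hypersurface with compact boundary that lies in a horizontal slab. Then $E$ has Euclidean volume growth. Its tangent cone at infinity is the horizontal hyperplane with some multiplicity $k\geq1$, and $E$ has at most $k$ ends.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm_order}]
Let $P$ and $Q$ be horizontal walls, given by the functions $u$ and $v$. A priori they could cross in the complement of $M$. The next claim excludes this whenever it matters.

\begin{claim}[walls around an end do not cross]\label{claim_cross}
If $\sigma_P(e)\geq0\geq\sigma_Q(e)$ for some end $e$, then $u\le v$ near infinity.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim_cross}]
Some representative $E$ of $e$ lies in $\{u\le y\le v\}$. By Lemma \ref{lem_slab}, the projection of $E$ meets every open cone of $\RR^n$ arbitrarily far out. Thus $w=v-u$ is nonnegative along a divergent sequence in every such cone. If $w$ has a nonzero limit at infinity, we are done.

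Otherwise $w=O(|x|^{2-n})$, and $w$ solves an equation $a^{ij}w_{ij}+b^iw_i=0$ with
\[
a^{ij}-\delta^{ij}=O(|x|^{2-2n}),\qquad b^i=O(|x|^{1-2n}),
\]
together with the corresponding bounds for the derivatives of the coefficients. The Kelvin transform $|z|^{2-n}w(z/|z|^2)$ is bounded. It solves a linear elliptic equation whose coefficients are Lipschitz across $z=0$ and which reduces to Laplace's equation at that point. Hence it extends across the origin.

By \cite{Aronszajn,Bers}, it either vanishes identically or equals a nonzero homogeneous harmonic polynomial up to terms of higher order. So either $w\equiv0$, or
\[
w=|x|^{2-n-l}\big(Y(x/|x|)+o(1)\big)
\]
for a nonzero spherical harmonic $Y$ of degree $l$. In the second case $Y\geq0$ by the first paragraph. Thus $Y$ is a positive constant, and $w>0$ near infinity.
\end{proof}

Suppose that $\sigma_P(e)<\sigma_P(e')$ and $\sigma_Q(e)>\sigma_Q(e')$. Claim \ref{claim_cross} applied to $e'$ gives $u\le v$. Applied to $e$, with the two walls interchanged, it gives $v\le u$. Then $\sigma_P=\sigma_Q$, a contradiction. Hence
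\begin{equation}\label{eq_sigma}
e<e'\quad\Longrightarrow\quad \sigma_Q(e)\le\sigma_Q(e')\ \text{ for every horizontal wall }Q.
\end{equation}
This shows that $e<e'$ and $e'<e$ cannot both hold. It also gives transitivity: if $\sigma_P(e)<\sigma_P(e')$ and $e'<e''$, then $\sigma_P(e)<\sigma_P(e'')$. Any two distinct ends are comparable by Proposition \ref{prop_wall}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_middle}]
Let $e_1\le e_2$ be middle ends. There is an end below $e_1$ and an end above $e_2$, so there are horizontal walls $P$ and $Q$ with $\sigma_P(e_1)\geq0$ and $\sigma_Q(e_2)\le0$. By \eqref{eq_sigma},
\[
\sigma_P(e)\geq 0\geq\sigma_Q(e)\qquad\text{whenever } e_1\le e\le e_2 .
\]
Take a large sphere $\partial B_\rho$ transverse to $M$. Let $E$ be the closure of the union of those components of $M\setminus\overline B_\rho$ that lie weakly above $P$ and weakly below $Q$. Then $E$ has compact boundary, lies in a horizontal slab, and contains a representative of every end between $e_1$ and $e_2$.

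By Lemma \ref{lem_slab}, $E$ has finitely many ends. This proves (2). It also shows that these ends are isolated, since the ends of $E$ form an open subset of the space of ends of $M$. Applying the lemma to a representative of $e_1$ inside $E$ gives the rest of (1).
\end{proof}

It remains to prove the lemma. Euclidean volume growth in a slab is due to Colding--Minicozzi \cite{CM}. We give a short proof that allows a boundary, modelled on the universal superharmonic functions of \cite{CKMR}.

\begin{proof}[Proof of Lemma \ref{lem_slab}]
After scaling and translating, $|y|\le1$ on $E$. Put $s=|x|$ and $t=|\nabla y|^2$, where derivatives are taken along $E$. Then
\[
\Delta y^2=2t,\qquad \Delta s^2=2(n-t),\qquad |\nabla s|^2\geq1-t .
\]
Hence, for $a>0$,
\[
\Delta s^{-a}=as^{-a-2}\big((a+2)|\nabla s|^2-n+t\big)\geq as^{-a-2}\big(a+2-n-(a+1)t\big).
\]
Consider the function
\[
G=s^{2-n}+(y^2+4n)s^{1-n}.
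\]
Using the previous inequality for $a=n-2$ and $a=n-1$, we get for $s\geq1$
\[
\Delta G\geq(2-Cs^{-1})s^{1-n}t+4n(n-1)s^{-n-1}-4(n-1)s^{-n}\sqrt t .
\]
Since $4(n-1)s^{-n}\sqrt t\le s^{1-n}t+4(n-1)^2s^{-n-1}$, it follows that
\begin{equation}\label{eq_G}
\Delta G\geq\tfrac12s^{1-n}t\qquad\text{for large }s.
\end{equation}

Fix a regular value $\lambda_0>0$ of $G$ so small that $\{G\le\lambda_0\}$ misses $\partial E$ and \eqref{eq_G} holds there. Put $\Phi(\lambda)=\int_{\{G=\lambda\}}|\nabla G|$. For regular values $\lambda\in(0,\lambda_0)$, the set $\{\lambda\le G\le\lambda_0\}$ is compact, and the integral of $\Delta G$ over it equals $\Phi(\lambda_0)-\Phi(\lambda)$. By \eqref{eq_G} and the coarea formula,
\[
\int_{\{G\le\lambda_0\}}s^{1-n}t\le2\Phi(\lambda_0),\qquad \int_{\{G\le\lambda\}}|\nabla G|^2\le\lambda\Phi(\lambda_0).
\]
Moreover, $s^{1-n}|\nabla s|\le|\nabla G|+2s^{1-n}\sqrt t$ and $1\le|\nabla s|^2+t$. Thus
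\[
s^{2-2n}\le2|\nabla G|^2+9s^{2-2n}t .
\]
For large $r$ we have $G\le2r^{2-n}$ on $\{r\le s\le2r\}$. Integrating over this set gives
\[
(2r)^{2-2n}\,|E\cap\{r\le s\le2r\}|\le Cr^{2-n}+Cr^{1-n}.
\]
So $E$ has Euclidean volume growth.

Every tangent cone at infinity is supported in $\{y=0\}$. By the constancy theorem, it is this hyperplane with an integer multiplicity $k$, which is the density at infinity. The same applies to each unbounded component of $E\setminus B_r$, and each of these contributes at least one to $k$.
\end{proof}

\section{Ends of finite topology in $\RR^4$}\label{sec_collin}

In this final section we prove Theorem \ref{thm_collin}. So $n=3$, the group $H_2(M;\ZZ_2)$ is finite, and \eqref{eq_curv} holds.

\begin{proof}[Proof of Theorem \ref{thm_collin}]
The boundaries of $k$ disjoint end representatives span a subspace of $H_2(M;\ZZ_2)$ of dimension at least $k-1$. To see this, intersect them with proper lines that join two ends. Hence $M$ has finitely many ends.

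Fix an end, and let $E$ be a representative that has only this end. By Proposition \ref{prop_wall} we may assume that $E$ lies weakly on one side of a horizontal wall. After a reflection, $y$ is then bounded below on $E$.

\begin{claim}[finite lower limit]\label{claim_liminf}
The lower limit of $y$ at infinity in $E$ is finite.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim_liminf}]
Otherwise $y$ is a proper harmonic function on $E$. Its flux through high level sets is then constant, so $\int_{\{y<T\}}|\nabla y|^2\le CT$ for large $T$. Let $\chi$ vanish near $\partial E$ and equal one outside a compact set. The compactly supported functions $\chi\,(1-y/T)_+$ have bounded Dirichlet energy, and they converge to $\chi$ as $T\to\infty$. This contradicts \eqref{eq_sob}, since $E$ has infinite volume.
\end{proof}

After a vertical translation, this lower limit is zero. We define the \emph{lower envelope} $U:\RR^3\to\RR$ by
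\[
U(x)=\min\Big\{1,\ \inf_{(x',y')\in E}\big(y'+|x-x'|\big)\Big\}.
\]
It is $1$-Lipschitz, and $U(x')\le y'$ for all $(x',y')\in E$. If $U(x)<1$, then the infimum is attained at some \emph{contact point} $(x',y')$, and $|x-x'|$ is bounded independently of $x$. Consequently,
\begin{equation}\label{eq_liminf}
\liminf_{|x|\to\infty}U(x)=0 .
\end{equation}
Fix $R$ so large that, for $|x|\geq R$, we have $|U(x)|\le1$ and no contact point lies on $\partial E$.

Let $(x',y')$ be a contact point for such an $x$. The hypersurface $E$ lies above the downward cone of slope one with vertex $(x,U(x))$, and touches it at $(x',y')$. So the tangent plane of $E$ there has slope at most one, and slope exactly one if $x'\ne x$.

\begin{claim}[supersolution]\label{claim_super}
Put $a=(1+|\nabla U|^2)^{-1/2}$. Then $\Div(a\nabla U)\le0$ weakly in $\{|x|>R\}$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim_super}]
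Suppose that $U(x_0)<1$, with contact point $(x',y')$. Near this point $E$ is the graph of a solution $f$ of the minimal surface equation. For $x$ near $x_0$ we have
\[
U(x)\le f(x-x_0+x')+|x_0-x'|,
\]
with equality at $x_0$. If $U(x_0)=1$, we use the constant solution $1$ instead. Thus $U$ is touched from above at every point by a smooth solution. The size of its domain and its $C^2$ norm are locally uniformly controlled, because the contact points stay in a compact subset of $E\setminus\partial E$.

Hence $U$ is locally semiconcave, and satisfies the inequality wherever it is twice differentiable. Apply the minimal surface operator to the mollifications of $U$. The resulting functions are locally uniformly bounded above, and converge almost everywhere to a nonpositive function. The claim follows from Fatou's lemma.
\end{proof}

\begin{claim}[energy estimate]\label{claim_energy}
We have $\int_{\{|x|>R\}}|x|^{-1}|\nabla U|^2<\infty$.
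\end{claim}

\begin{proof}[Proof of Claim \ref{claim_energy}]
Note that $\frac12\le a\le1$ and $1-a\le|\nabla U|^2$. Testing Claim \ref{claim_super} with $(1-U)\varphi^2$, for a standard cutoff $\varphi$, gives $\int_{\{r<|x|<2r\}}|\nabla U|^2\le Cr$ for $r\geq 2R$. Therefore
\begin{equation}\label{eq_cacc}
\int_{\{|x|>R\}}|x|^{-2}|\nabla U|^2<\infty .
\end{equation}
Now let $\zeta=\varphi/|x|$, where $\varphi$ is a standard cutoff that equals one on $\{2R\le|x|\le r\}$ and is supported in $\{R<|x|<2r\}$. Since $1/|x|$ is harmonic, we have $\int|\Delta\zeta|\le C$ and $|\nabla\zeta|\le C|x|^{-2}$, uniformly in $r$. Testing with $(1-U)\zeta$ gives
\[
\int a|\nabla U|^2\zeta\le\int a(1-U)\nabla U\cdot\nabla\zeta\le\frac12\int(1-U)^2\Delta\zeta+2\int|\nabla U|^2|\nabla\zeta| .
\]
By \eqref{eq_cacc}, the right hand side stays bounded as $r\to\infty$.
\end{proof}

Write $S_r=\{|x|=r\}\subset\RR^3$.

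\begin{claim}[spheres in the end]\label{claim_spheres}
There are radii $r_j\to\infty$ such that
\[
\Gamma_j=\{(x,U(x)):x\in S_{r_j}\}
\]
is a smooth embedded sphere in $E\cap\{|y|\le1\}$ of area $4\pi r_j^2+o(1)$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim_spheres}]
Put $\tau(r)=c(\log r)^{-1/2}$. By \eqref{eq_curv}, we can fix $c>0$ so that $|A|\le1/(10\tau(r))$ on $E\cap B_{2r}$ for all large $r$. For almost every large $r$, set
\[
\mathcal E(r)=\int_{S_r}|\nabla U|^2+\frac1{\tau(r)}\int_{\{||x|-r|<2\tau(r)\}}|\nabla U|^2 .
\]
By Claim \ref{claim_energy} and Fubini's theorem, $\int^\infty \mathcal E(r)\,dr/r<\infty$. Since $\int^\infty dr/(r\log r)=\infty$, there are $r_j\to\infty$ with
\begin{equation}\label{eq_good}
\mathcal E(r_j)\log r_j\to0 .
\end{equation}
We may assume that $U$ is differentiable at almost every point of $S_{r_j}$. Write $\tau_j=\tau(r_j)$.

We first show that $U\to0$ uniformly on $S_{r_j}$. Let $\overline U$ be the mean of $U$ over $S_r$. For $x\in S_r$ and $\delta\in(0,1)$, the usual potential estimate on a $2$-sphere and the bound $|\nabla U|\le1$ give
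\[
|U(x)-\overline U|\le C\int_{S_r}\frac{|\nabla U(z)|}{|x-z|}\,dz\le C\delta+C\Big(\log\frac{2r}\delta\int_{S_r}|\nabla U|^2\Big)^{1/2}.
\]
By \eqref{eq_good}, the oscillation of $U$ on $S_{r_j}$ tends to zero. Next, let $m(r)=\min_{S_r}U$. By the minimum principle, $m(r)\geq\min\{m(r'),m(r'')\}$ whenever $R<r'<r<r''$. Together with \eqref{eq_liminf}, this forces $m(r)\to0$. Thus $\max_{S_{r_j}}|U|\to0$.

We now locate the contact points. For any $x_j\in S_{r_j}$, the functions
\[
z\mapsto\tau_j^{-1}\big(U(x_j+\tau_jz)-U(x_j)\big)
\]
are $1$-Lipschitz on $\{|z|<2\}$. Their Dirichlet energy is at most $\tau_j^{-2}\mathcal E(r_j)$, which tends to zero by \eqref{eq_good}. So they converge uniformly to zero. Hence, for large $j$,
\begin{equation}\label{eq_flat}
|U(z)-U(x)|\le\tau_j/10\qquad\text{whenever }x\in S_{r_j}\text{ and }|z-x|<2\tau_j .
\end{equation}

Let $x\in S_{r_j}$, and let $(x',y')$ be a contact point for $x$. Along the segment from $x$ to $x'$ the function $U$ decreases at unit rate, so $|x-x'|\le\tau_j/10$ by \eqref{eq_flat}. Suppose that $x'\ne x$. Then $E$ has slope one at $(x',y')$. Follow the geodesic of $E$ that starts there in the direction of steepest descent, for length $\tau_j$. Along it, $y$ has initial derivative $-1/\sqrt2$, and its second derivative is at most $1/(10\tau_j)$. The endpoint $(z,y'')$ therefore satisfies $|z-x|<2\tau_j$ and
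\[
U(z)\le y''\le y'-\tau_j/2\le U(x)-\tau_j/2 .
\]
This contradicts \eqref{eq_flat}. Thus $x'=x$, that is, $(x,U(x))\in E$.

Near this point $E$ is a single smooth graph, since it is properly embedded and its tangent plane is not vertical. As $U$ is continuous, it agrees with the graph function on $S_{r_j}$ near $x$. So $\Gamma_j$ is a smooth embedded sphere. Its area lies between $4\pi r_j^2$ and $4\pi r_j^2+\mathcal E(r_j)$.
\end{proof}

\begin{claim}[density one]\label{claim_density}
We have $\lim_{s\to\infty}|E\cap B_s|/s^3\le4\pi/3$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim_density}]
Let $K$ be the union of $\overline{M\setminus E}$ with a compact connected subset of $M$ that contains $\partial E$ and $M\cap\{x=0,\ |y|\le1\}$. Then $K$ is closed and connected. It is noncompact, because $M$ has another end. Passing to a subsequence, we may assume that the $\Gamma_j$ are disjoint from $K$ and from each other. Any compact domain in $M$ bounded by some of the $\Gamma_j$ is then disjoint from $K$.

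No $\Gamma_j$ bounds a compact domain. Indeed, such a domain would lie in $\{|y|\le1\}$ by the maximum principle, and its projection to $\RR^3$ would have degree one mod $2$ over the origin. So it would meet $K$. Hence $[\Gamma_j]\ne0$ in $H_2(M;\ZZ_2)$.

This group is finite, so we may assume that all $[\Gamma_j]$ are equal. Then for $j>1$ there is a compact domain $D_j\subset M\setminus K\subset E$ with $\partial D_j=\Gamma_1\cup\Gamma_j$. A point off these two spheres lies in $D_j$ exactly when a generic path to it from $K$ crosses $\Gamma_1\cup\Gamma_j$ an odd number of times. Since the $\Gamma_j$ diverge, the intersection of $D_j$ with any given compact set is independent of $j$ for large $j$.

The limit is a closed domain $D\subset E$ with $\partial D=\Gamma_1$. It is noncompact because $[\Gamma_1]\neq0$. As $E$ has only one end, $E\setminus D$ is bounded.

Put $b=\frac13\int_{\Gamma_1}p\cdot\eta$, where $\eta$ is the conormal of $D$. By Claim \ref{claim_spheres}, for large $j$,
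\[
|D_j|-b=\frac13\int_{\Gamma_j}p\cdot\eta\le\frac13(r_j+1)\big(4\pi r_j^2+1\big).
\]
Fix $s$ with $\Gamma_1\subset B_s$. For large $j$, we apply \eqref{eq_mono} to $D_j$ and get
\[
\frac{|D\cap B_s|-b}{s^3}=\frac{|D_j\cap B_s|-b}{s^3}\le\frac{|D_j|-b}{r_j^3}\le\frac{4\pi}3+o(1).
\]
Letting first $j\to\infty$ and then $s\to\infty$ proves the claim.
\end{proof}

By Claim \ref{claim_density}, every tangent cone at infinity of $E$ has density one, and so is a hyperplane of multiplicity one. By Theorem \ref{thm_reg}, the end is planar. On a planar end $|A|=O(|p|^{-3})$, so $|A|^3$ is integrable there. Since $M$ has finitely many ends, the theorem follows.
\end{proof}

\end{document}
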